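\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\qedsymbol}{$\rhd$}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\bx}{\mathbf x}
\newcommand{\bk}{\mathbf k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fA}{\mathfrak A}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ind}{\mathbf 1_{t\ge0}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\op}[1]{[\![#1]\!]}
\newcommand{\as}[1]{\textbf{\textsf{(#1)}}}
\newcommand{\head}[1]{\medskip\noindent\textbf{\textsf{#1}}}

\title{Paracontrolled calculus and the universality of singular stochastic PDEs}
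\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a general invariance principle for subcritical semilinear singular stochastic PDEs. After local renormalisation, their lattice discretisations and their continuous regularisations converge to the same limit, for smooth nonlinearities and for noises that need not be Gaussian. The proof rests on a paracontrolled representation whose algebraic, probabilistic and analytic parts are all self-contained. Two consequences are emphasized. Finite difference schemes for generalised KPZ systems converge to the solution given by regularity structures, in the full subcritical regime. Weakly nonlinear lattice models with a general smooth nonlinearity and non-Gaussian noise converge to the polynomial equation predicted by weak universality, also in the full subcritical regime.
\end{abstract}

\maketitle

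\section{Introduction}

The generalised KPZ system
\begin{equation}\label{gkpz}
(\partial_t-\Delta)u=\Gamma(u)(\nabla u,\nabla u)+h(u)+\sigma(u)\xi
\end{equation}
on the $d$-dimensional torus is a model case of singular stochastic partial differential equation (PDE). When the noise $\xi$ has regularity $\alpha-2$, with $0<\alpha<1$, neither the first nor the last product is classically defined. Such equations owe much of their interest to the belief that they describe discrete random systems on large scales, whatever their microscopic details, as Brownian motion describes random walks. We prove a general theorem of this kind.

In the continuum, the theory of regularity structures \cite{Hai,BHZ,CH,BCCH,HS} solves subcritical equations in an automatic way. On lattices one has analytic frameworks, due to Hairer and Matetski \cite{HM}, Erhard and Hairer \cite{EH}, and Martin and Perkowski \cite{MP}. Renormalisation and convergence have however been established one equation at a time; see also \cite{CM,BN,AC,DGR}. Paracontrolled calculus \cite{GIP,BB} is well suited to lattices, but it has lacked the generality of regularity structures. Bailleul and Hoshino proved in \cite{BH} that models and modelled distributions are parametrised by paracontrolled data. They inferred that a paracontrolled treatment of general equations should be possible, and pointed out that renormalisation had not been developed within that calculus. A general paracontrolled ansatz was recently given by Bruned and Moench \cite{BM}.

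We take up this programme with a nonlinear form of the paracontrolled ansatz. Write the equation as $u=X+Kf$, where $X$ is given and the force $f$ is the right hand side. Split $K=\sum_jK_j$ and $X=\sum_jX_j$ into pieces living at scale $2^{-j}$, and let $u_j=\sum_{i\le j}(X_i+K_if)$ be the low frequency part of $u$. The ansatz reads
\begin{equation}\label{ansatz}
K_jf=K_jF_{j-1}[u_{j-1}]+\text{small remainder}.
\end{equation}
The functional $F_{j-1}$ is a finite sum of random multilinear \emph{reference operators}, which act on the coefficients of the equation evaluated at $u_{j-1}$. For white noise, the sum over $j$ of the terms $K_j(\sigma(u_{j-1})\xi)$ in \eqref{ansatz} is a paraproduct of $\sigma(u)$ with $K\xi$. Working with operators rather than reference distributions removes any need for a Leibniz rule or a chain rule, so lattices and the continuum are treated at once.

Say that a sequence $u^N$ \emph{converges in law to $u$ up to time} $T_*$ if every subsequence has a further subsequence that can be realised with $(u,T_*)$ on one probability space so that the following holds almost surely: for each $T<T_*$, the function $u^N$ is eventually defined up to time $T$ and converges there to $u$.

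\begin{thm}\label{main1}
Consider a semilinear system, and a sequence of lattice or continuous approximations of it, satisfying assumptions \as{A-D}. There are deterministic local counterterms, of the form \eqref{counter}, such that the solutions of the renormalised approximations converge in law, jointly with the noise, up to an explosion time $T_*>0$. The convergence holds in the sense of distributions, and is uniform for the components of positive regularity.

The limit is the unique maximal paracontrolled solution of the system. It is a function of the limit noise, and this function depends only on the limit kernels, the limit coefficients and the law of the limit noise.
\end{thm}

The assumptions are stated in Section \ref{SecAssump}. Assumption \as{A} is subcriticality. Assumption \as{B} asks that the noise have all moments and be a sum over scales of pieces with finite range of dependence. Assumption \as{C} is the usual condition ruling out divergent variances; see \cite{Hai24} for what happens without it. Assumption \as{D} concerns only the initial time, and can be met for every system by switching the equation on smoothly.

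\medskip

We single out two consequences. Let $\pi$ be a finitely supported symmetric probability on $\Z^d$, with covariance $2\,\mathrm{Id}$, whose random walk is irreducible and aperiodic. Let $1/\eps$ be an integer. Let $\eta(n,\bx)$, for $n\in\Z$ and $\bx\in(\Z/\eps^{-1}\Z)^d$, be i.i.d.\ centred random vectors with a fixed law that has identity covariance and all moments. Set $\eta^\eps(t,\bx)=\eps^{-(d+2)/2}\eta(t/\eps^2,\bx/\eps)$. We write $\pi_\eps$ for the image of $\pi$ on $\eps\Z^d$, and $\nabla_{\!\eps}$ for the centred difference gradient. \emph{Regular kernels}, defined in Section \ref{SecKernels}, are smooth and asymptotically homogeneous kernels. The space-time Green function of $\pi$ is one, of order $2$.

\medskip

$\bullet$ The first consequence is a Donsker theorem for \eqref{gkpz}. Let $\xi^\eps$ be one of the following noises.
\begin{itemize}
\item[(i)] White noise: $d=1$, $\alpha=1/2$ and $\xi^\eps=\eta^\eps$.
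\item[(ii)] Correlated noise: $\alpha\in(0,1)$, $\alpha>1-d/2$, and $\xi^\eps$ is the moving average of $\eta^\eps$ by a regular kernel of order $\alpha-1+d/2$, truncated at macroscopic times.
\item[(iii)] Spatial white noise: $d\in\{2,3\}$, $\alpha=2-d/2$ and $\xi^\eps=\eps^{-d/2}\eta(0,\bx/\eps)$.
\end{itemize}
For $d\ge2$, case (ii) covers the whole subcritical range.

\begin{thm}\label{main2}
Let $\Gamma,h,\sigma$ be smooth. There are vector fields $c_\eps$, in a fixed finite dimensional space, such that for each $\alpha$-H\"older initial condition the solution of
\begin{equation}\label{scheme}
u(t+\eps^2)=\pi_\eps*u(t)+\eps^2\Big(\Gamma(u)(\nabla_{\!\eps}u,\nabla_{\!\eps}u)+h(u)+\sigma(u)\xi^\eps-c_\eps(u)\Big)(t)
\end{equation}
converges in law, uniformly, up to an explosion time. The law of the limit depends neither on $\pi$ nor on the law of $\eta$. In cases \emph{(i)} and \emph{(ii)} one can choose $c_\eps$ so that the limit is the BPHZ solution of \eqref{gkpz}, with Gaussian noise, given by the theory of regularity structures.
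\end{thm}

$\bullet$ The second consequence concerns weak universality, where the microscopic model does not resemble the limit equation. Take $m\in\{0,1\}$, with $m=0$ for reaction-diffusion models and $m=1$ for growth models. Let $R$ be a regular kernel of order $\beta$. Set $U^0=R*(\mathbf 1_{n\ge0}\eta)$ and $\Xi(n)=U^0(n+1)-\pi*U^0(n)$. If $R$ is the Green function then $\Xi=\eta$; other orders give noises with power law correlations. Set $\nu=\frac{d+2}2+m-\beta$, and let $k\ge2$ be an integer such that
\begin{equation}\label{wucond}
\nu>0,\qquad (k-1)\nu<2-m,\qquad k\nu<\tfrac{d+2}{2}.
\end{equation}
The last two inequalities are subcriticality and the variance condition. Consider the vector-valued recursion on the unit lattice
\begin{equation}\label{micro}
U(n+1)=\pi*U(n)+\Xi(n)+\eps^{2-m-(k-1)\nu}\,(\Phi+P_\eps)\big(\nabla_{\!1}^mU(n)\big).
\end{equation}
Let $Y_\infty=(\nabla_{\!1}^mR*\eta)(0)$, computed on the infinite lattice, and set $\langle\Phi\rangle(y)=\E\Phi(Y_\infty+y)$. Denote by $\Phi_k$ the term of degree $k$ in the Taylor expansion of $\langle\Phi\rangle$ at $0$.

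\begin{thm}\label{main3}
Assume \eqref{wucond}, and let $\Phi$ be smooth, with all its derivatives of polynomial growth. If $k\nu\ge2$, assume also that $\Phi$ is odd and $\eta$ is symmetric. There are polynomials $P_\eps$ of degree less than $k$ such that, for each smooth macroscopic initial condition, $u^\eps(t,\bx)=\eps^{m-\nu}U(t/\eps^2,\bx/\eps)$ converges in law as a distribution, up to an explosion time, to the paracontrolled solution of
\begin{equation}\label{macro}
(\partial_t-\Delta)u=\Phi_k(\nabla^mu)+\xi .
\end{equation}
Here $\xi$ is the Gaussian scaling limit of $\Xi$. This solution is also the limit of the classical solutions of \eqref{macro} with mollified noise and a polynomial counterterm of degree less than $k$. The $P_\eps$ converge to the unique polynomial $P$ of degree less than $k$ such that $\langle\Phi+P\rangle(y)=O(|y|^k)$.
\end{thm}

With $\Xi=\eta$, the choice $(d,m,k)=(1,1,2)$ gives the KPZ equation and its coupled versions, and $(3,0,3)$ gives the $\Phi^4_3$ equation. For $d\ge4$, $m=0$ and $k=3$ one reaches every subcritical $\Phi^4$ equation with $\nu>0$.

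Weak universality for KPZ was proved by Hairer and Quastel \cite{HQ} for polynomial nonlinearities, by Hairer and Xu \cite{HX} for general ones with Gaussian noise, and by Kong, Wang and Xu \cite{KWX} with Poisson noise. Furlan and Gubinelli \cite{FG} treated $\Phi^4_3$ with Gaussian noise. In the full subcritical regime, Duch \cite{Du} treated polynomial nonlinearities, and Gabriel and Tempelmayr \cite{GT} proved the convergence of the models associated with odd analytic nonlinearities. All these works are set in the continuum. To our knowledge, Theorem \ref{main3} is the first to give convergence of solutions for non-polynomial microscopic nonlinearities in the full subcritical regime.

\medskip

A few remarks situate the method and its limits.
\begin{itemize}
\item Describing a solution by effective forces that depend on the scale is an idea of Kupiainen \cite{Ku}, made systematic by Duch \cite{Du}; see also \cite{FeG}. The use of a truncated flow with a remainder comes from \cite{DGR}. The use of nonlocal elementary differentials for non-polynomial equations comes from Chandra and Ferdinand \cite{CF}, who solve the scalar equation \eqref{gkpz} in the continuum with Gaussian noise. We borrow these three ideas. We do not use the parametrisation theorem of \cite{BH}.
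\item Our stochastic estimate uses no diagrams, cumulants or spectral gap. It uses finite range of dependence at each scale, in the spirit of \cite{BGM}, and a moment inequality for independent sums. Moreover the last scale of the expansion may be much larger than the mesh of the lattice. This is what reduces Theorem \ref{main3} to a polynomial problem.
\item The results are local in time and set on the torus, and we ask for smooth nonlinearities and all moments. Several of the works cited above need only finitely many derivatives, or allow noises that we do not cover.
\end{itemize}

Section \ref{SecFunc} sets the norms. The reference operators are constructed and renormalised in Section \ref{SecNoise}. Theorem \ref{main1} is proved in Section \ref{SecSol}, and Theorems \ref{main2} and \ref{main3} in Section \ref{SecApp}. Appendix \ref{App} contains an estimate on the lattice Green function.

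\head{Notations} $\bullet$ \emph{Points of $\R^{1+d}$ are written $x=(t,\bx)$. Balls $B(x,\la)$, lengths $|k|$ of multi-indices and degrees of polynomials in $x$ are parabolic, with time counting twice. We set $\la_j=2^{-j}$.}

$\bullet$ \emph{Noises, coefficients and solutions are $1$-periodic in space. Constants in $\lesssim$ never depend on the scale or on the approximation.}

\section{Functional setting}\label{SecFunc}

Fix an arbitrary time horizon $\bar T$. An approximation comes with an integer $N$, which tends to infinity along the sequence, a last scale $\delta=\la_N$, and a \emph{medium} $\Lambda$. The medium is either $\R^{1+d}$ with Lebesgue measure $\mu$, or a lattice $\eps^2\Z\times\eps\Z^d$ with $\eps\le\delta$, where $\mu$ gives mass $\eps^{d+2}$ to each site. A function $f$ on $\Lambda$ is identified with the distribution $f\mu$, and $Kf(x)=\int K(x-y)f(y)\mu(dy)$ for all $x\in\R^{1+d}$. We mostly omit $N$ from the notation. Limit objects correspond to $N=\infty$.

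An integer $r$ will be chosen in Proposition \ref{bphz}. For $j<N$ set
\[
|\phi|_{j,T}=\max_{k_0+\dots+k_d\le r}\ \sup_{t\le T}\ \la_j^{|k|}\,|\partial^k\phi(x)|.
\]
We drop $T$ when there is no restriction on time. A \emph{test function at scale $j$}, centred at $x$, is a smooth $\psi$ supported in $B(x,\la_j)$ with $|\psi|_j\le\la_j^{-d-2}$. We denote by $\|f\|_{j,T}$ the supremum of $|\langle f,\psi\rangle|$ over the test functions at scale $j$ supported in $\{t\le T\}$. For $j=N$, both $|\cdot|_{N,T}$ and $\|\cdot\|_{N,T}$ are the supremum norm on $\{t\le T\}$. Our forces vanish at negative times and our operators have bounded range, so only a bounded interval of negative times matters. Suprema are understood over that interval.

Let $j\le i\le N$. A partition of unity splits a test function at scale $j$ as
\begin{equation}\label{split}
\psi=(\la_i/\la_j)^{d+2}\sum_y\psi_y .
\end{equation}
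Here $y$ runs over $O((\la_j/\la_i)^{d+2})$ points of a parabolic grid of mesh comparable to $\la_i$, and $\psi_y$ is a bounded multiple of a test function at scale $i$ centred at $y$. Hence
\begin{equation}\label{mono}
\|f\|_{j,T}\lesssim\|f\|_{i,T},\qquad |\phi|_{i,T}\le|\phi|_{j,T}.
\end{equation}

A \emph{kernel of order} $\beta>0$ is a sum $K=\sum_{j=0}^NK_j$ with the following properties.
\begin{itemize}
\item Each $K_j$ is supported in $B(0,C\la_j)$ and vanishes for $t\le0$.
\item For $j<N$ it is smooth, with $|\partial^kK_j|\lesssim\la_j^{\beta-d-2-|k|}$ for every $k$. For fixed $j$ it converges with all its derivatives as $N\to\infty$.
\item One has $\sup_x\int|K_N(x-y)|\mu(dy)\lesssim\delta^\beta$, and $K_N$ is continuous if $\Lambda$ is a lattice.
\end{itemize}

\begin{lem}\label{schauder}
One has $|K_jf|_{j,T}\lesssim\la_j^\beta\|f\|_{j,T}$. If $j<N$ and $f$ vanishes on $\{t<T-h\}$, the right hand side can be multiplied by $1\wedge h\la_j^{-2}$.
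\end{lem}

\begin{proof}
The case $j=N$ is the definition. For $j<N$, the function $\la_j^{|k|-\beta}\partial^kK_j(x-\cdot)$ is a bounded sum of test functions at scale $j$ supported in the past of $x$. For the second claim we may assume $h\le\la_j^2$, and multiply $K_j$ by $\chi(t/h)$, where the cutoff $\chi$ equals $1$ on $[0,2]$. As $K_j$ vanishes to infinite order at $t=0$, the rescaled derivatives of this product are smaller than any power of $h\la_j^{-2}$.
\end{proof}

\section{From noises to paracontrolled systems}\label{SecNoise}

\subsection{Basic assumptions}\label{SecAssump}

A system has finitely many fields $u^a$, forces $f^b$ and interactions $\fl$. Each field is either \emph{given} or \emph{unknown}. Each unknown field $a$ and each interaction $\fl$ is attached to a force, denoted by $b(a)$ and $b(\fl)$. Before renormalisation the system reads, on $\Lambda$,
\begin{equation}\label{system}
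u^a=X^a\ \ (a\text{ given}),\qquad u^a=K^af^{b(a)}\ \ (a\text{ unknown}),\qquad f^b=\ind\sum_{b(\fl)=b}\zeta_\fl\,g_\fl(u).
\end{equation}
The kernel $K^a$ has order $\beta_a>0$. The given field $X^a=\sum_{j=0}^NX^a_j$ has a regularity exponent $\beta_a\in\R$. The coefficient $\zeta_\fl$ is a random function on $\Lambda$ with a degree $d_\fl\in\R$. Derivatives and finite differences of an unknown are further unknowns, with their own kernels. Given fields carry correlated noises, solutions of linear equations and initial conditions. The $\zeta_\fl$ carry constants, white noises and microscopic noises.

\head{Assumption (A) --} \emph{There are nonzero exponents $\alpha_a$, and exponents $\rho_b$, such that $\alpha_a<\beta_a$ for given fields and $\alpha_a=\rho_{b(a)}+\beta_a$ for unknown fields. Each $g_\fl$ is a polynomial in the $u^a$ with $\alpha_a<0$, whose coefficients are smooth functions of $x$ and of the other fields. Its monomials $u^m$ belong to a fixed finite set and satisfy}
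\[
d_\fl+m\cdot\alpha>\rho_{b(\fl)}.
\]
\emph{The coefficients may depend on $N$ if they converge locally uniformly with all their derivatives.}

\medskip

Fix $\kappa\in(0,1)$ such that the inequalities $\alpha_a<\beta_a$ and $d_\fl+m\cdot\alpha>\rho_{b(\fl)}$ hold with a margin $2\kappa$. Set
\[
\gamma=1+\max_b\,(-\rho_b)_+,\qquad n_*=\lceil\gamma/\kappa\rceil .
\]
In the next assumption, either $D=d+2$ and distances are measured in space-time, or $D=d$ and they are measured in space only. The second case is meant for static noises. Spatial distances are those of the torus.

\head{Assumption (B) --} \emph{There are fields $\mathring\zeta_\fl$ and $\mathring X^a_j$, for $1\le j\le N$, jointly stationary under the translations of $\Lambda$, with $\zeta_\fl=\mathring\zeta_\fl$ for $t\ge C\delta^2$ and $X_j^a=\mathring X^a_j$ for $t\ge C\la_j^2$. Moreover the following holds.}
\begin{enumerate}
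\item \emph{For all $p<\infty$, $\theta>0$ and $k$, with $k=0$ if $j=N$, one has uniformly in $x$}
\[
\|\zeta_\fl(x)\|_{L^p}\lesssim\delta^{d_\fl},\qquad \Big\|\sup_{B(x,\delta)}|\zeta_\fl|\Big\|_{L^p}\lesssim\delta^{d_\fl-\theta},\qquad \Big\|\sup_{B(x,\la_j)}|\partial^kX^a_j|\Big\|_{L^p}\lesssim\la_j^{\beta_a-|k|},
\]
\emph{and likewise for the stationary fields.}
\item \emph{For $1\le j\le N$, the restrictions of $\big(\zeta,\mathring\zeta,(X_i,\mathring X_i)_{i\ge j}\big)$ to two sets at distance at least $C\la_j$ are independent.}
\item \emph{Set $c_\fl=\E\mathring\zeta_\fl$ if $d_\fl<0$, and $c_\fl=0$ otherwise. The distributions $\ind(\zeta_\fl-c_\fl)$ and $\mathring\zeta_\fl-c_\fl$, and the smooth functions $X_j^a$ and $\mathring X_j^a$ for fixed $j$, converge jointly in law. We call this family the noise.}
\end{enumerate}

\medskip

Our \emph{trees} are finite and rooted. They have two kinds of nodes, vertices and leaves, and the root is a vertex. Each vertex $v$ carries an interaction $\fl(v)$ and each edge carries a field. An edge carrying a given field ends at a leaf. An edge carrying an unknown field $a$ ends at a vertex $v$ with $b(\fl(v))=b(a)$. The multi-index $n(v)$ counts the edges of each type leaving $v$, and we set
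\[
g_v=\partial_u^{n(v)}g_{\fl(v)} .
\]
We keep only the trees in which, for each $v$, the derivatives in the fields with $\alpha_a<0$ do not kill all the monomials of $g_{\fl(v)}$. Write $\sharp\tau$ for the number of nodes of $\tau$, $S(\tau)$ for its number of automorphisms, and $b(\tau)$ for the force of its root. Its \emph{degree} is
\[
|\tau|=\sum_{\text{vertices}}d_{\fl(v)}+\sum_{\text{edges}}\beta_a .
\]
The relation $\alpha_a=\rho_{b(a)}+\beta_a$ gives
\begin{equation}\label{degree}
|\tau|=\rho_{b(\tau)}+\sum_{\text{vertices}}\omega_v+\sum_{\text{leaves}}(\beta_a-\alpha_a),\qquad \omega_v:=d_{\fl(v)}-\rho_{b(\fl(v))}+n(v)\cdot\alpha .
\end{equation}
By \as{A}, every term in the two sums is at least $2\kappa$. Trees of nonpositive degree thus have at most $n_*$ nodes.

\head{Assumption (C) --} \emph{One has $d_\fl\ge-D/2$ for all $\fl$, and $|\tau|>-D/2$ whenever $\sharp\tau\ge2$.}

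\medskip

Suppose signs are attached to the $\zeta_\fl$ and to the given fields, so that multiplication by these signs preserves the law of $(\zeta,\mathring\zeta,(X_j,\mathring X_j)_{j\ge1})$. Taking all signs positive is allowed. A tree is \emph{odd} if the product of the signs of its nodes is $-1$.

\head{Assumption (D) --} \emph{One of the following holds.}
\begin{itemize}
\item Sharp start. \emph{Every tree of degree at most $-2$ is odd.}
\item Smooth start. \emph{The $g_\fl$ vanish for $t\le0$, and $\zeta=\mathring\zeta$ and $X_j=\mathring X_j$ for $j\ge1$.}
\end{itemize}
With a smooth start the factor $\ind$ has no effect on the equation, and we replace it by $1$ in all that follows.

\medskip

We now describe the counterterms. Choose $\delta'\in[\delta/2,\delta]$, a multiple of $\eps$ in the lattice case. For $|k|\le\gamma$, let $\partial_\delta^kz(x)$ be the derivative $\partial^k$ at $x$ of the Lagrange interpolation polynomial of $z$ on the grid
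\[
x+\big\{(-n_0\delta'^2,\delta'n_1,\dots,\delta'n_d)\,;\ 0\le n_0\le\lceil\gamma\rceil,\ |n_i|\le\lceil\gamma\rceil\big\}.
\]
This difference operator only involves present and past values. It agrees with $\partial^k$ on polynomials of degree at most $\gamma$, and $|\partial_\delta^kz|\lesssim\la_j^{-|k|}|z|_j$ for every $j\le N$. For $\bk=(k_v)_v$ set $|\bk|=\sum_v|k_v|$. The counterterms are
\begin{equation}\label{counter}
C^b[u]=\sum_{b(\tau)=b}\frac1{S(\tau)}\sum_{|\bk|\le-|\tau|}c_{\tau,\bk}\prod_v\partial_\delta^{k_v}\big(g_v(u)\big).
\end{equation}
The constants $c_{\tau,\bk}$ will depend only on the kernels and on the law of the stationary fields. The \emph{renormalised system} is \eqref{system} with the force replaced by
\begin{equation}\label{renorm}
f^b=\ind\Big(\sum_{b(\fl)=b}\zeta_\fl\,g_\fl(u)-C^b[u]\Big)+e^b .
\end{equation}
The term $e$ is an error vanishing for $t<0$, needed for Theorem \ref{main3}. We measure a solution by
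\[
\fM(T)=\sup_{j\le N}\ \max_{a\text{ unknown}}\ \la_j^{-\alpha_a}\,|K_j^af^{b(a)}|_{j,T}.
\]
For finite $N$ this is a continuous function of $T$, with $\fM(0)=0$. Solutions are taken maximal: they exist up to $\bar T$ or until $\fM$ explodes. When $e=0$ they are given by an explicit recursion on a lattice, and by Picard iteration in the continuum.

The error is \emph{negligible} if, for each $M$, with probability tending to one, $\fM(T)\le M$ implies $|e^b|\le\delta^{\rho_b+\gamma}$ on $\{t\le T\}$. We prove Theorem \ref{main1} for the unknown fields, and for any negligible error.

\subsection{The reference operators}

To each tree with $\sharp\tau\le n_*$ and each $0\le j\le N$ we attach an operator $A_{j,\tau}$. It is multilinear in a family $z=(z_v)$ of functions indexed by the vertices of $\tau$, and its values are functions on $\Lambda$. If $\tau$ is a single vertex with interaction $\fl$, set $c_{\tau,0}=c_\fl$, let the other $c_{\tau,\bk}$ be zero, and set $A_{j,\tau}[z]=\ind(\zeta_\fl-c_\fl)z$ for all $j$. For $\sharp\tau\ge2$ set
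\[
A_{N,\tau}[z]=-\ind\sum_{|\bk|\le-|\tau|}c_{\tau,\bk}\prod_v\partial^{k_v}_\delta z_v,\qquad A_{j-1,\tau}=A_{j,\tau}+B_{j,\tau},
\]
where
\begin{equation}\label{defB}
B_{j,\tau}[z]=\sum_{\tau'\subsetneq\tau}A_{j,\tau'}\Big[\Big(z_v\prod_{\mathsf e}W_{j,\mathsf e}[z]\Big)_{v\in\tau'}\Big].
\end{equation}
The sum is over the proper subtrees containing the root. The product is over the edges $\mathsf e$ of $\tau$ that leave $v$ and are not in $\tau'$. If $\mathsf e$ carries a given field $a$ then $W_{j,\mathsf e}=X^a_j$. If it carries an unknown field $a$ and leads to the branch $\sigma$, then $W_{j,\mathsf e}[z]=K_j^aA_{j-1,\sigma}[z]$. Only trees with fewer nodes than $\tau$ appear in \eqref{defB}.

The operators $\mathring A$ and $\mathring B$ are defined in the same way, with the same constants, from the stationary fields and without the factor $\ind$. The \emph{effective forces} are
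\[
F_j^b[\phi]=\sum_{b(\tau)=b,\ \sharp\tau\le n_*}\frac1{S(\tau)}\,A_{j,\tau}\big[(g_v(\phi))_v\big].
\]
Equation \eqref{renorm} says that $f=F_N[u]+e$. We regard $X_j$ as a vector of fields whose unknown components are zero, and $K_jf=(K^a_jf^{b(a)})_a$ as a vector whose given components are zero. Let $F_j^s$ be $F_j$ with the term of each tree multiplied by $s^{\sharp\tau}$.

\begin{lem}\label{butcher}
The functions $F_j^s\big[\phi+sX_j+K_jF^s_{j-1}[\phi]\big]$ and $F^s_{j-1}[\phi]$ have the same Taylor expansion at $s=0$ up to order $n_*$.
\end{lem}

\begin{proof}
This is the computation behind the composition rule for Butcher series \cite{Bu}. In the first function, expand each $g_v$ around $\phi$ by Taylor's formula, and each $F^s_{j-1}$ into its trees. One gets a sum over the trees $\tau'$ with ordered lists of new leaves and branches attached to their vertices. The weight of a term is the inverse of the product of $S(\tau')$, of the Taylor factorials, and of the symmetry factors of the branches. By the orbit-stabiliser formula, this is the sum over the isomorphism classes of pairs $\tau'\subset\tau$, each weighted by the inverse of its number of automorphisms. The same formula identifies the latter sum with $\sum_\tau S(\tau)^{-1}\sum_{\tau'\subset\tau}$. The term $\tau'=\tau$ gives $A_{j,\tau}$ and the others give $B_{j,\tau}$.
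\end{proof}

An induction on \eqref{defB} gives two further properties.
\begin{itemize}
\item \emph{Locality.} The values at $x$ of $A_{j,\tau}[z]$ and $B_{j,\tau}[z]$ depend only on $z$, $\zeta$ and $(X_i)_{i\ge j}$, in the part of $B(x,C\la_j)$ with times at most $t$.
\item With a sharp start these values vanish for $t<0$. In all cases they agree with those of $\mathring A_{j,\tau}$ and $\mathring B_{j,\tau}$ for $t\ge C\la_j^2$.
\end{itemize}

\subsection{Renormalisation}

Let $E$ be a deterministic multilinear operator indexed by the vertices of $\tau$, which has bounded range and commutes with the translations of $\Lambda$. Its \emph{local part} is
\[
\Loc E\,[z]=\sum_{|\bk|\le-|\tau|}E\Big[\Big(\frac{y^{k_v}}{k_v!}\Big)_v\Big](0)\ \prod_v\partial_\delta^{k_v}z_v .
\]
For $\sharp\tau\ge2$ we define the constants $c_{\tau,\bk}$, recursively in $\sharp\tau$, as the coefficients of $\sum_{i=1}^N\Loc\E\mathring B_{i,\tau}$. With this choice
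\begin{equation}\label{flow}
A_{j,\tau}=\sum_{j<i\le N}\Big(B_{i,\tau}-\ind\Loc\E\mathring B_{i,\tau}\Big)-\ind\sum_{1\le i\le j}\Loc\E\mathring B_{i,\tau}.
\end{equation}
By induction, the change of signs in \as{D} multiplies each operator by the sign of its tree. The operators of an odd tree therefore have mean zero, and its constants vanish.

For $j<N$, let $\op{A}_{j,x}$ be the supremum of $|\langle A[z],\psi\rangle|$ over $|z_v|_j\le1$ and over the test functions $\psi$ at scale $j$ centred at $x$. For $j=N$, take the supremum of $|A[z]|$ on $\Lambda\cap B(x,\delta)$ instead. The next statement is our BPHZ theorem.

\begin{prop}\label{bphz}
There is an integer $r$, depending only on the exponents of the system and on $n_*$, such that for all $p<\infty$ and $\theta>0$
\[
\big\|\op{A_{j,\tau}}_{j,x}\big\|_{L^p}+\big\|\op{B_{j,\tau}}_{j,x}\big\|_{L^p}\lesssim\la_j^{|\tau|-\theta},\qquad |c_{\tau,\bk}|\lesssim\delta^{|\tau|+|\bk|-\theta}.
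\]
The same bounds hold for $\mathring A$ and $\mathring B$.
\end{prop}

\begin{proof}
We argue by induction on $\sharp\tau$, starting with $r\ge\gamma+2$. Increasing $r$ decreases the operator norms, and we do so finitely many times. We take $p\ge2$ and $\theta$ small. The stationary operators are treated in the same way, without boundary terms. In Steps 3 and 4 we fix $j<N$, deterministic functions $z_v$ with $|z_v|_j\le1$, and a test function $\psi$ at scale $j$.

\head{Step 1. The increments.} Let $\sharp\tau\ge2$. By locality and Lemma \ref{schauder}, the norm $|\cdot|_j$ of $K_j^aA_{j-1,\sigma}[z]$ near $x$ is at most a constant times $\la_j^{\beta_a}\prod|z_v|_j$ times a sum of boundedly many norms $\op{A_{j,\sigma}+B_{j,\sigma}}_{j,y}$. Formula \eqref{defB}, assumption \as{B-1} and H\"older's inequality then give the bound on $B_{j,\tau}$, for all $1\le j\le N$.

\head{Step 2. The local parts.} Let $|\tau|\le0$ and $E=\E\mathring B_{i,\tau}$. The function $x\mapsto E[((\cdot-x)^{k_v})_v](x)$ is constant on $\Lambda$. Integrate it against a nonnegative test function at scale $i$ whose $\mu$-integral is bounded below, and expand the powers. Step 1 shows that the coefficient of index $\bk$ in $\Loc E$ is $O(\la_i^{|\tau|+|\bk|-\theta})$. This exponent is negative, so summing over $i$ gives the bound on $c_{\tau,\bk}$. It also gives, for every $j\le N$ and $|z_v|_j\le1$,
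\begin{equation}\label{coarse}
\sum_{i\le j}\big|\Loc\E\mathring B_{i,\tau}[z]\big|\lesssim\sum_{i\le j}\sum_{|\bk|\le-|\tau|}\la_i^{|\tau|+|\bk|-\theta}\la_j^{-|\bk|}\lesssim\la_j^{|\tau|-\theta}.
\end{equation}
This controls the second sum in \eqref{flow}, and in particular $A_{N,\tau}$.

\head{Step 3. The fine scales.} We claim that for some $\omega>-|\tau|$ and all $i>j$
\begin{equation}\label{fine}
\Big\|\big\langle(B_{i,\tau}-\ind\Loc\E\mathring B_{i,\tau})[z],\psi\big\rangle\Big\|_{L^p}\lesssim\la_i^{|\tau|-\theta}(\la_i/\la_j)^{\omega}.
\end{equation}
Split $\psi$ as in \eqref{split}. If $|\tau|>0$ there is no local part, and Step 1 gives \eqref{fine} with $\omega=0$. Assume now $|\tau|\le0$.

Consider first the fluctuation. By locality and \as{B-2}, the centred variables $\langle(B_{i,\tau}-\E B_{i,\tau})[z],\psi_y\rangle$ fall into boundedly many families of independent variables. When $D=d$, this holds after summing those with the same spatial position. The Marcinkiewicz-Zygmund inequality bounds their contribution by $\la_i^{|\tau|-\theta}(\la_i/\la_j)^{D/2}$, and $D/2>-|\tau|$ by \as{C}.

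Consider next the expectation. It vanishes if $\tau$ is odd, so with a sharp start we may assume $|\tau|>-2$. The pieces $\psi_y$ supported in $\{t<0\}$ then contribute nothing. Those that meet $\{0\le t\le C\la_i^2\}$ form a proportion $O((\la_i/\la_j)^2)$ of all pieces. By Steps 1 and 2 they contribute $O(\la_i^{|\tau|-\theta}(\la_i/\la_j)^2)$, and $2>-|\tau|$.

On the remaining pieces, and on all pieces with a smooth start, the expectation is $(E-\Loc E)[z]$. Let $q=\lfloor-|\tau|\rfloor$. By translation invariance and the exactness of the $\partial^k_\delta$, this vanishes when the $z_v$ are polynomials whose degrees add up to at most $q$. Expand each $z_v$ around $y$ up to degree $q$. On $B(y,C\la_i)$, the term of degree $n$ has norm $|\cdot|_i$ of order $(\la_i/\la_j)^n$, and the remainder has norm of order $(\la_i/\la_j)^{q+1}$. By multilinearity these pieces contribute $O(\la_i^{|\tau|-\theta}(\la_i/\la_j)^{q+1})$, and $q+1>-|\tau|$.

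This proves \eqref{fine}. Summing over $i$ and using \eqref{flow} and \eqref{coarse}, we obtain
\begin{equation}\label{pointwise}
\big\|\langle A_{j,\tau}[z],\psi\rangle\big\|_{L^p}\lesssim\la_j^{|\tau|-\theta}.
\end{equation}

\head{Step 4. Single vertices.} These start the induction. The case $j=N$ is \as{B-1}. For $j<N$, the argument of Step 3 with $i=N$ bounds the fluctuation of $\langle\ind(\zeta_\fl-c_\fl)z,\psi\rangle$ by $\delta^{d_\fl}(\delta/\la_j)^{D/2}$. The mean is $O(\delta^{d_\fl})$ if $d_\fl\ge0$. It is $O(\delta^{d_\fl}(\delta/\la_j)^2)$ if $-2<d_\fl<0$, and it is zero if $d_\fl\le-2$, by \as{D}. All these quantities are $O(\la_j^{d_\fl})$, so \eqref{pointwise} holds.

\head{Step 5. The supremum.} By locality we may cut the $z_v$ off outside a box of size $C\la_j$ around $x$. Expand the $z_v$ and $\psi$ in Fourier series on that box, and multiply the modes by a fixed cutoff. The mode $n\in\Z^{1+d}$ has norm $|\cdot|_j$ of order $(1+|n|)^r$. If $z_v$ and $\psi$ are normalised with $r+d+2$ derivatives, their normalised coefficients are $O((1+|n|)^{-r-d-2})$. Summing \eqref{pointwise} over the modes bounds $\op{A_{j,\tau}}_{j,x}$, with $r+d+2$ in place of $r$.
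\end{proof}

Step 4 also shows that
\begin{equation}\label{vanish}
\text{if }d_\fl>-D/2,\text{ then }\ind(\zeta_\fl-c_\fl)\text{ tends to }\ind\lim\E\mathring\zeta_\fl\text{ if }d_\fl=0,\text{ and to }0\text{ otherwise},
\end{equation}
and similarly for $\mathring\zeta_\fl-c_\fl$. Define the size of the reference data by
\[
\fA=\sup_{j,\tau,x}\la_j^{\kappa-|\tau|}\big(\op{A_{j,\tau}}_{j,x}+\op{B_{j,\tau}}_{j,x}\big)+\sup_{j,a}\la_j^{\kappa-\beta_a}|X_j^a|_{j,\bar T},
\]
with $x$ in our bounded time interval. At scale $j$ the supremum over $x$ is controlled by a maximum over $O(\la_j^{-d-2})$ points. Proposition \ref{bphz} with $p$ large thus shows that the moments of $\fA$ are bounded uniformly in $N$.

\begin{prop}\label{data}
Every subsequence has a further subsequence that can be realised on one probability space so that, almost surely, $\fA$ stays bounded, the noise converges, and $\langle A_{j,\tau}[z],\psi\rangle$ converges for all $j,\tau$ and all smooth $z,\psi$. The limit operators are measurable functions of the limit noise. These functions depend only on the limit kernels and on the law of the limit noise.
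\end{prop}

\begin{proof}
Consider the noise, the variable $\fA$, the local norms of the operators $A$ and $\mathring A$, and their values on a countable dense family of $(z,\psi)$. This family is tight. Skorokhod's theorem and the bounds on the norms give the first claim.

We prove the second by induction on $\sharp\tau$, for $A$ and $\mathring A$ together. Single vertices are part of the noise. For fixed $i$, the functions $W_{i,\mathsf e}[z]$ converge pointwise and are locally bounded in $C^{r+1}$, so they converge locally in $C^r$. Formula \eqref{defB} therefore holds in the limit. It expresses $B_{i,\tau}$ and $\mathring B_{i,\tau}$ in terms of smaller trees. The moment bounds give the convergence of $\E\mathring B_{i,\tau}$. By the formula used in Step 2, the coefficients of its local part converge to limits determined by the limit of $\E\mathring B_{i,\tau}$. Also $\partial_\delta^kz\to\partial^kz$. Hence each term of \eqref{flow} converges to a function of the limit noise of the required kind.

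By \eqref{fine}, the terms with $i>J$ have a sum whose $L^2$ norm tends to zero as $J\to\infty$, uniformly in $N$. By Fatou's lemma, \eqref{flow} holds in the limit as a series converging in $L^2$. This determines $A_{j,\tau}$, and likewise $\mathring A_{j,\tau}$.
\end{proof}

\section{From paracontrolled systems to solutions}\label{SecSol}

This section is deterministic until its last paragraph. We fix $T\le\bar T$, omit it from the norms, and set
\[
[\phi]_j=\max_a\la_j^{-(\alpha_a\wedge0)}|\phi^a|_{j,T},\qquad \|f\|_j^*=\max_b\la_j^{-\rho_b}\|f^b\|_{j,T}.
\]
Lemma \ref{schauder} and \eqref{mono} give, for $i\ge j$,
\begin{equation}\label{star}
[K_jf]_j\le\max_a\la_j^{-\alpha_a}|K^a_jf^{b(a)}|_{j,T}\lesssim\|f\|_j^*,\qquad \|f\|_j^*\lesssim(\la_j/\la_i)^{\gamma-1}\|f\|_i^* .
\end{equation}
Constants may now depend on an upper bound $M$ for $\fA$ and for the norms of the fields involved.

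\subsection{The remainder}

Let $F_j^{(n)}$ be the part of $F_j$ given by the trees with $n$ nodes. Set
\[
I_j(\phi,w)=F_j\big[\phi+X_j+K_jF_{j-1}[\phi]+w\big]-F_{j-1}[\phi].
\]

\begin{lem}\label{lip}
The maps $F_j^{(n)}$ and $F_{j-1}^{(n)}$ are smooth from $[\,\cdot\,]_j$ to $\|\cdot\|_j^*$. On bounded sets they are $O(\la_j^{(2n-1)\kappa})$, and so is each of their derivatives. On bounded sets one also has
\begin{align*}
\|I_j(\phi,w)\|_j^*&\lesssim\la_j^\gamma+\la_j^\kappa[w]_j,\\
\|I_j(\phi,w)-I_j(\phi',w')\|_j^*&\lesssim\big(\la_j^\gamma+\la_j^\kappa[w]_j\big)[\phi-\phi']_j+\la_j^\kappa[w-w']_j .
\end{align*}
\end{lem}

\begin{proof}
A monomial $u^m$ of $g_{\fl(v)}$ contributes to $|g_v(\phi)|_{j,T}$ a power of $\la_j$ with exponent $\sum_{\alpha_a<0}(m_a-n_a(v))\alpha_a$. By \as{A} this is at least $2\kappa-\omega_v$. Thus
\begin{equation}\label{source}
|g_v(\phi)|_{j,T}\lesssim\la_j^{2\kappa-\omega_v},
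\end{equation}
and the same holds for the derivatives in $\phi$. A function on $\{t\le T\}$ extends by reflection to all times with a comparable norm, and by locality the extension does not affect $A[z]$ before time $T$. Multiplying the bounds \eqref{source} by the operator norm $O(\la_j^{|\tau|-\kappa})$ and using \eqref{degree} gives the first claim.

Let $H(s,\phi)$ be the difference of the two functions in Lemma \ref{butcher}, and set $s=\la_j^{-\kappa}s'$. We have $[X_j]_j\lesssim\la_j^\kappa$ and $(2n-1)\kappa\ge n\kappa$. So all the derivatives of $H$ in $(s',\phi)$ are bounded for $0\le s'\le1$. By Lemma \ref{butcher} and Taylor's formula at $s'=\la_j^\kappa$, both $I_j(\phi,0)=H(1,\phi)$ and its derivative in $\phi$ are $O(\la_j^{(n_*+1)\kappa})$, hence $O(\la_j^\gamma)$. Finally, the derivatives $\partial_wI_j$ and $\partial_\phi\partial_wI_j$ are $O(\la_j^\kappa)$ by the first claim.
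\end{proof}

Given $f$, set
\[
u_j=\sum_{i\le j}(X_i+K_if),\qquad \mathcal R_j=f-F_j[u_j].
\]
Since no $\alpha_a$ is zero, $[u_j]_j\lesssim\fA+\fM(T)$. From $u_j=u_{j-1}+X_j+K_jF_{j-1}[u_{j-1}]+K_j\mathcal R_{j-1}$ we get the basic identity
\begin{equation}\label{rem}
\mathcal R_{j-1}-\mathcal R_j=I_j(u_{j-1},K_j\mathcal R_{j-1}).
\end{equation}
The argument $K_j\mathcal R_{j-1}=K_jf-K_jF_{j-1}[u_{j-1}]$ is bounded for $[\,\cdot\,]_j$ in terms of $\fA$ and $\fM(T)$.

\begin{prop}\label{apriori}
Let $f$ solve the renormalised system. Assume that $\fA\le M$, that $\fM(T)\le M$, and that $|e^b|\le\delta^{\rho_b+\gamma}$ up to time $T$. If $N$ is large enough in terms of $M$, then for $1\le j\le N$
\[
\|\mathcal R_{j-1}\|^*_j\lesssim\la_j^\gamma,\qquad \|f\|_j^*\lesssim\la_j^\kappa .
\]
\end{prop}

\begin{proof}
Set $r_j=\la_j^{-\gamma}\|\mathcal R_{j-1}\|_j^*$. We have $\mathcal R_N=e$. Summing \eqref{rem} and using \eqref{star} and Lemma \ref{lip}, we get
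\[
r_j\lesssim1+\sum_{i=j}^N\frac{\la_i}{\la_j}\big(1+\la_i^\kappa r_i\big).
\]
Hence $\max_{i\ge j}r_i\lesssim1+\la_j^\kappa\max_{i\ge j}r_i$. This bounds $r_j$ for all $j\ge j_0$, where $j_0$ depends only on $M$. For these $j$, the bound on $f=F_{j-1}[u_{j-1}]+\mathcal R_{j-1}$ follows from Lemma \ref{lip}. For $j<j_0$, we bound $f$ by \eqref{star}, and then $\mathcal R_{j-1}$ by Lemma \ref{lip}.
\end{proof}

\subsection{Paracontrolled solutions}

Assume now that the reference data converge as in Proposition \ref{data}. The limit data satisfy \eqref{defB}, locality and the bound on $\fA$. Lemma \ref{lip} and identity \eqref{rem} thus hold for them, at every scale. The precise form of \eqref{ansatz} is the following.

\begin{defn}
A \textbf{\textsf{paracontrolled solution}} on $\{t<T_*\}$ is a distribution $f$ vanishing for $t<0$ such that, for each $T<T_*$,
\[
\sup_j\|f\|_j^*<\infty,\qquad \sup_{j\ge1}\ \la_j^{-\gamma}\,\big\|f-F_{j-1}[u_{j-1}]\big\|_j^*<\infty .
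\]
Its unknown fields are the $K^af^{b(a)}$.
\end{defn}

\begin{prop}\label{unique}
Two paracontrolled solutions agree on their common domain.
\end{prop}

\begin{proof}
Let $f$ and $f'$ agree on $\{t<T-h\}$. By locality, so do their remainders. Set
\[
\mathsf a=\sup_{j,a}\la_j^{-\alpha_a}\big|K^a_j(f-f')^{b(a)}\big|_{j,T},\qquad \mathsf b=\sup_{j\ge1}\la_j^{-\gamma}\|\mathcal R_{j-1}-\mathcal R'_{j-1}\|_j^* .
\]
We have $[u_j-u_j']_j\lesssim\mathsf a$. Lemma \ref{lip} gives $\|f-f'\|_j^*\lesssim\la_j^\kappa(\mathsf a+\mathsf b)$ for $j\ge1$, and then for $j=0$ by \eqref{star}. Since $\la_j^\kappa(1\wedge h\la_j^{-2})\le h^{\kappa/2}$, Lemma \ref{schauder} gives
\[
\mathsf a\lesssim h^{\kappa/2}(\mathsf a+\mathsf b).
\]
By \eqref{star}, $\mathcal R_i$ tends to zero as a distribution, so \eqref{rem} can be summed to infinity. Lemmas \ref{lip} and \ref{schauder} then give
\[
\mathsf b\lesssim\sup_j\sum_{i\ge j}\frac{\la_i}{\la_j}\Big(\mathsf a+\la_i^\kappa(1\wedge h\la_i^{-2})\,\mathsf b\Big)\lesssim\mathsf a+h^{\kappa/2}\mathsf b .
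\]
Thus $\mathsf a=\mathsf b=0$ for small $h$. The size of $h$ is uniform on compact subintervals of the common domain, so we conclude in finitely many steps.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

We restore the index $N$. Assume that the reference data converge, and that for each integer $M$ the bound on the error holds for all large $N$. Set
\[
T_M^N=\sup\{T\le\bar T\,;\ \fM^N(T)\le M\},\qquad T_*=\sup_M\,\limsup_NT_M^N .
\]

\head{$\bullet$ Limit points.} Suppose that $T_M^N\to T'$ along a subsequence. By Proposition \ref{apriori}, a further subsequence of $f^N$ converges as a distribution on $\{t<T'\}$. For fixed $j$, the functions $K_jf^N$ and $u_j^N$ then converge locally with all their derivatives. So $F^N_{j-1}[u^N_{j-1}]$ converges to $F_{j-1}[u_{j-1}]$. The bounds of Proposition \ref{apriori} pass to the limit, which is therefore a paracontrolled solution. By Proposition \ref{unique}, all these limits are restrictions of one solution $f$ on $\{t<T_*\}$. Write $\fM$ for its size.

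\head{$\bullet$ Exit times.} Suppose moreover that $T_M^N<\bar T$ along the subsequence, so that $\fM^N(T_M^N)=M$. By Proposition \ref{apriori}, the term of index $j$ in $\fM^N(T^N_M)$ is $O(\la_j^\kappa)$. The value $M$ is thus attained at an index bounded in terms of $M$. The corresponding functions $K_jf^N$ vanish for $t\le0$ and are bounded in $C^{r+1}$ up to time $T_M^N$. It follows that
\begin{equation}\label{exit}
T'>0,\qquad \sup_{T<T'}\fM(T)\ge M .
\end{equation}
Hence $T_*>0$, and if $T_*<\bar T$ then $\fM$ explodes at $T_*$. So $f$ is the maximal solution. Given $T<T''<T_*$, choose $M>\fM(T'')$. Then \eqref{exit} shows that $\liminf_N T_M^N\ge T''$. By compactness and uniqueness, the whole sequence $f^N$ converges to $f$ up to time $T$.

\head{$\bullet$ The fields.} Let $K$ be any kernel of order $\beta>0$, applied to the force of index $b$. Each $K_jf^{N}$ converges. If $\beta+\rho_b>0$, the bound $|K_jf^N|\lesssim\la_j^{\beta+\rho_b}$ gives the uniform convergence of $Kf^N$. In general, for $\psi$ smooth and supported in $\{t<T\}$,
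\[
\int(K_jf^N)\,\psi\,d\mu=\langle f^N,\psi_j\rangle,\qquad \psi_j(y)=\int K_j(x)\psi(x+y)\mu(dx).
\]
The function $\psi_j$ is supported in $\{t<T\}$ and has $C^r$ norm $O(\la_j^\beta)$. So $Kf^N$ converges as a distribution.

\medskip

Proposition \ref{data} and the negligibility of the error put us almost surely in the above situation, along a subsequence of any given subsequence. The pair $(f,T_*)$ is determined by the limit kernels, coefficients and reference data, and Proposition \ref{data} says what these data depend on. This proves Theorem \ref{main1}. \hfill$\rhd$

\section{From lattice models to singular stochastic PDEs}\label{SecApp}

\subsection{Kernels, noises and initial conditions}\label{SecKernels}

A \emph{regular kernel of order} $\beta>0$ is a smooth function $R$ on $\R^{1+d}$, even in $\bx$ and vanishing for $t\le0$, such that
\[
|\partial^kR(x)|\lesssim(1+|t|^{1/2}+|\bx|)^{\beta-d-2-|k|}
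\]
for all $k$, and such that $R^\eps(x)=\eps^{\beta-d-2}R(t/\eps^2,\bx/\eps)$ converges pointwise away from $0$. The Green function $G(n,\bx)=\mathbf 1_{n\ge1}\pi^{*(n-1)}(\bx)$ extends to a regular kernel of order $2$, whose limit is the heat kernel; see Lemma \ref{green}. The operator $G^\eps$ inverts
\[
\mathcal L_\eps u(t)=\eps^{-2}\big(u(t+\eps^2)-\pi_\eps*u(t)\big).
\]

Let $\chi_j$ be the rescaling to scale $\la_j$ of an even cutoff equal to $1$ near $0$. Set $R_N=\chi_NR^\eps$, and $R_j=(\chi_j-\chi_{j+1})R^\eps$ for $1\le j<N$. The remaining part $(1-\chi_1)R^\eps$ is multiplied by a fixed cutoff at large times. This cutoff is part of the definition of the noise (ii). In the other cases it acts after time $\bar T+1$ and has no effect. Since $R$ vanishes to infinite order at $t=0$, the truncated part decays rapidly in $\bx$, uniformly in $\eps$. We periodise it, multiply it by a compactly supported function whose integer translates sum to one, and call the result $R_0$. This does not change its action on periodic functions.

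We get in this way a kernel of order $\beta$ in the sense of Section \ref{SecFunc}, for any $\delta\ge\eps$. If $\beta>1$, the $\nabla_{\!\eps}R_j$ form a kernel of order $\beta-1$. The same construction, applied to the limit of $R^\eps$, gives kernels for the continuous medium with the same limits.

\smallskip

Set $X_j=R_j(\ind\eta^\eps)$ and $\mathring X_j=R_j\eta^\eps$. By the Marcinkiewicz-Zygmund inequality and Sobolev embedding, they satisfy \as{B-1} with exponent $\beta-\frac{d+2}2$ for $j<N$, and also for $j=N$ if $\delta\simeq\eps$. Finite range is clear. Lindeberg's theorem gives joint convergence in law, with $\eta^\eps$ replaced in the limit by a Gaussian white noise. The same properties hold in the continuum, with the same limit, when $\eta^\eps$ is replaced by a white noise mollified at scale $\delta$. Our mollifiers are compactly supported and even in space.

\smallskip

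Initial conditions are given fields too. Let $\chi(t)$ vanish for $t\le-1$ and equal $1$ near $0$, and set $\iota=\mathbf 1_{t<0}\mathcal L_\eps(\chi u_0)$. For $t\ge0$, the function $w=G^\eps\iota$ is the linear evolution of $u_0$. Its pieces $w_j=G_j\iota$ converge, and vanish for $t\ge C\la_j^2$, so we take $\mathring w_j=0$. If $u_0$ is smooth then $\iota$ is bounded, so $w$ and $\nabla_{\!\eps}w$ satisfy \as{B-1} with exponent $1$. If $u_0$ is $\alpha$-H\"older and $\delta\simeq\eps$, summation by parts in space gives $\|\iota\|_j\lesssim\la_j^{\alpha-2}$, and the exponents are $\alpha$ and $\alpha-1$. In the continuum the same holds after mollifying $u_0$ at scale $\delta$.

\subsection{Finite difference schemes}

We prove Theorem \ref{main2}. Take $\delta\in[\eps,2\eps)$ and write $u=w+G^\eps f$. The unknown fields are the components of $G^\eps f$ and $\nabla_{\!\eps}G^\eps f$. The given fields are those of $w$ and $\nabla_{\!\eps}w$. In case (ii), $\xi^\eps$ is a further given field, of exponent $\alpha-2$. In cases (i) and (iii) its components are the coefficients $\zeta_\fl$ of the interactions $\sigma$, with $d_\fl=\alpha-2=-D/2$. All other interactions have $\zeta_\fl=1$ and $d_\fl=0$.

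Fix $0<\alpha'<\alpha''<\alpha$. Assumption \as{A} holds with $\rho=\alpha'-2$, with exponents $\alpha'$ for the fields and $\alpha'-1$ for their gradients, and with exponent $\alpha''-2$ for the noise (ii). Assumption \as{B} was checked above.

\head{$\bullet$ Power counting.} In a tree, let $n$ be the number of noises and of leaves coming from the initial condition. Let $\ell$ be the number of gradient factors of the $\Gamma$-vertices that are not differentiated. Let $i$ count the $h$-vertices and, in case (ii), the $\sigma$-vertices without a noise leaf. Then
\[
|\tau|=n\alpha+\ell+2i-2,\qquad n+\ell+i\ge1+\sharp\{\Gamma\text{-vertices}\}.
\]
All degrees are thus at least $\alpha-2>-2$. A tree with at least two nodes has degree at least $2\alpha-2$, except for a $\sigma$-vertex with its noise leaf alone in case (ii), where $\alpha-2>-D/2$. So \as{C} and \as{D} hold.

Trees with a leaf from the initial condition have zero constants, as $\mathring w=0$. The other trees with $\sharp\tau\ge2$ and $|\tau|\le0$ have $i=0$, $n\ge1$ and $\ell\le1$. Their number of gradient edges has the parity of $\ell$, so the reflection $\bx\mapsto-\bx$ multiplies $\E\mathring B_{j,\tau}$ by $(-1)^\ell$. If $\ell=1$ then $|\tau|>-1$, and the only constant $c_{\tau,0}$ vanishes. If $\ell=0$, the constants with $|\bk|=1$ vanish. The counterterm \eqref{counter} is therefore a vector field $c_\eps(u)$. It lies in a fixed finite dimensional space and does not depend on $h$.

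Theorem \ref{main1} now gives the convergence of \eqref{scheme}. It also applies to equation \eqref{gkpz} with mollified Gaussian noise, with a counterterm $\bar c_\delta(u)$ of size $O(\delta^{\alpha-2-\theta})$, and gives the same limit in law. This proves the first two claims.

\head{$\bullet$ Identification with the BPHZ solution.} We use the following consequence of \cite{Hai,BHZ,CH,BCCH}, in cases (i) and (ii). There are vector fields $c'_\delta$, of size $O(\delta^{\alpha-2})$ in a fixed finite dimensional space, such that the classical solutions of \eqref{gkpz} with mollified noise, mollified initial condition and counterterm $c'_\delta$ converge in probability. The convergence is in the parabolic $C^{\alpha''}$ norm, up to a positive explosion time, and the limit is the BPHZ solution. (The BPHZ counterterms containing $\nabla u$ vanish by the same reflection symmetry.)

These classical solutions solve our renormalised system with drift $h+h_\delta$, where $h_\delta=\bar c_\delta-c'_\delta$. Take $\kappa$ small compared with $\alpha'$ and $\alpha''-\alpha'$. Then $h_\delta=o(\delta^{\rho+2\kappa})$.

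We first note that bounds on $\fA$ and on the $C^{\alpha''}$ norm of $u$ up to time $T$ imply a bound on $\fM(T)$, for small $\delta$. Indeed $f=(\partial_t-\Delta)(u-w)$, so
\begin{equation}\label{holder}
\|f\|_{j,T}\lesssim\la_j^{\alpha''-2},\qquad j<N .
\end{equation}
This bounds the terms $j<N$ in $\fM$ by some $M/2$. As long as $\fM\le M$, the equation gives $\|f\|_N^*\lesssim\delta^\kappa$. By continuity $\fM$ cannot reach $M$.

We now show that $h_\delta$ is bounded. Otherwise $h_\delta=L_\delta\hat h_\delta$ along a subsequence, with $L_\delta\to\infty$ and $\hat h_\delta\to\hat h\ne0$. Start from a constant $y$ such that $\hat h(y)\neq0$. For suitable $T$ and $M$, the bounds above hold with probability bounded below, and we argue on that event. Choose $j$ with $\la_j^{\rho+2\kappa}\simeq L_\delta$, so that $j\to\infty$ and $j<N$. At scale $j$ and at all finer scales, \eqref{source} holds for the drift $h+h_\delta$. So do Lemma \ref{lip} and the bound on $\mathcal R_{j-1}$ in Proposition \ref{apriori}, whose proof for $j\geq j_0$ involves only these scales.

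Test $f=F_{j-1}[u_{j-1}]+\mathcal R_{j-1}$ against a multiple $\psi$ of a test function at scale $j$, with unit integral and centre $(2\la_j^2,0)$. The remainder and the trees with at least two nodes contribute $O(\la_j^{\rho+3\kappa})$. So do the single vertices $\Gamma$, $\sigma$ and $h$, as $\kappa$ is small, and so does $f$, by \eqref{holder}. Hence $\langle\hat h_\delta(u_{j-1}),\psi\rangle=O(\la_j^\kappa)$. But $u_{j-1}$ tends to $y$ on the support of $\psi$. So $\hat h(y)=0$, a contradiction.

Let $h_0$ be a limit point of $h_\delta$. By Theorem \ref{main1} and the bound on $\fM$, the BPHZ solution coincides, up to its explosion time, with the paracontrolled solution with drift $h+h_0$. Replacing $c_\eps$ by $c_\eps-h_0$ completes the proof of Theorem \ref{main2}. \hfill$\rhd$

\subsection{Weak universality}

We prove Theorem \ref{main3}. The argument of $\Phi$ in \eqref{micro} is of order one, so $\Phi$ cannot be expanded around zero. We expand it around the part of the linear field that lives below a mesoscopic scale $\delta\gg\eps$. The Taylor coefficients become noises with range of dependence $\delta$, and what is left of the argument is small.

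Choose $\bar\nu>\nu$ such that
\[
(k-1)\bar\nu<2-m,\qquad k\bar\nu<\tfrac{d+2}2,\qquad\text{and }k\bar\nu<2\text{ if }k\nu<2 .
\]
Choose $N$ with $\delta^{\bar\nu}\simeq\eps^\nu$. Let $P$ range over a bounded set of polynomials of degree less than $k$, taken odd if $k\nu\ge2$. With $P$ in place of $P_\eps$, the rescaled recursion \eqref{micro} reads
\[
u=R^\eps(\ind\eta^\eps)+w+G^\eps f,\qquad f=\ind\,\eps^{-k\nu}(\Phi+P)\big(\eps^\nu\nabla^m_{\!\eps}u\big).
\]
Write $\eps^\nu\nabla_{\!\eps}^mu=Y+\eps^\nu\phi$, where
\[
Y=\eps^\nu\,\nabla^m_{\!\eps}R_N(\ind\eta^\eps),\qquad \phi=X+\nabla^m_{\!\eps}w+\nabla_{\!\eps}^mG^\eps f,\qquad X=\sum_{j<N}\nabla_{\!\eps}^mR_j(\ind\eta^\eps).
\]
The given fields $X$ and $\nabla_{\!\eps}^mw$ have exponents $-\nu$ and $1$. The kernel $\nabla^m_{\!\eps}G^\eps$ has order $2-m$. As $\nu>0$, the function $\nabla^m_{\!1}R$ is square summable. So $Y$ has bounded moments, and its stationary version at a point converges in law to $Y_\infty$, since $\delta/\eps\to\infty$.

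Taylor's formula up to an order $L\ge k$ gives
\begin{equation}\label{taylor}
f=\ind\sum_{|n|\le L}\zeta_n\,\phi^n+e,\qquad \zeta_n=\frac{\eps^{(|n|-k)\nu}}{n!}\,\partial^n(\Phi+P)(Y),
\end{equation}
where $|n|$ is here the ordinary length. We give $\zeta_n$ the degree $d_n=(|n|-k)\bar\nu$.

\head{$\bullet$ The assumptions.} Give all the fields the same exponent $\alpha\in(-\bar\nu,-\nu)$, and set $\rho=\alpha-2+m$. Then $d_n+|n|\alpha\ge-k\bar\nu$. This exceeds $\rho$ if $\alpha$ is close to $-\bar\nu$, so \as{A} holds for every $L$.

The field $Y$ has range of dependence $O(\delta)$, and is stationary after a time $O(\delta^2)$. A ball of radius $\delta$ contains a number of sites that is polynomial in $1/\delta$. The pointwise moment bounds on $\zeta_n$ therefore imply the bound on its supremum in \as{B-1}.

Consider a tree with $V$ vertices and $V'$ leaves of type $X$. Let $\ell$ be the number of factors $\phi$ that are not differentiated, plus the number of leaves from the initial condition. The total number of factors $\phi$ at the vertices is $V-1+V'+\ell$. Therefore
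\begin{equation}\label{wudeg}
|\tau|\ge(\ell-k)\bar\nu+(V-1)\big(2-m-(k-1)\bar\nu\big)+V'(\bar\nu-\nu).
\end{equation}
In particular $|\tau|\ge-k\bar\nu$, which gives \as{C}, and $|\tau|>m-2$ if $\ell\ge1$. If $k\nu<2$, no tree has degree at most $-2$. Otherwise the map $\eta\mapsto-\eta$ gives the sign $-1$ to $X$ and the sign $(-1)^{|n|+1}$ to $\zeta_n$. A tree then has sign $(-1)^{\ell+1}$, so the trees with $\ell=0$ are odd. Thus \as{D} holds.

By \eqref{vanish}, the $\zeta_n$ with $|n|\ne k$ have limit zero after recentring. For $|n|=k$ the limit is the constant $\partial^n\langle\Phi\rangle(0)/n!$, whatever $P$ is. This gives \as{B-3}.

If $\fM(T)\le M$ then, with probability tending to one, $\eps^\nu|\phi|\lesssim\delta^{\bar\nu+\alpha}$ up to time $T$. Also $\sup|Y|\le\delta^{-\theta}$ with probability tending to one, for any $\theta>0$. By the polynomial growth of the derivatives of $\Phi$, we get
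\[
|e|\lesssim\delta^{-k\bar\nu-1+(L+1)(\bar\nu+\alpha)} .
\]
As $\bar\nu+\alpha>0$, the error is negligible for $L$ large.

\head{$\bullet$ Tuning the polynomial.} Equation \eqref{taylor} has no counterterm. It is the renormalised system if $P$ is chosen so that \eqref{counter} vanishes identically.

Trees with a leaf from the initial condition have zero constants. By \eqref{wudeg}, the other trees with $\sharp\tau\ge2$ satisfy $|\tau|>(\ell-k)\bar\nu$. So only trees with $\ell<k$ contribute. The terms of \eqref{counter} with $\bk\ne0$ vanish, for the following reasons. If $\ell=0$, the functions $g_v$ are constant. If $\ell\ge1$ and $m=1$, then $|\tau|>-1$. If $\ell\ge1$ and $m=0$, then $|\tau|>-2$, and the constants with $|\bk|=1$ vanish by the symmetry $\bx\mapsto-\bx$.

The counterterm is thus a polynomial $\sum_{|n|<k}C_n(P)\phi^n$, which is odd if $k\nu\ge2$. Its coefficients are polynomial functions of $P$. The single vertex contributes $\E\mathring\zeta_n$ to $C_n(P)$. By Proposition \ref{bphz}, each larger tree with $\ell=|n|$ contributes $O(\delta^{|\tau|-\theta})$, which is $o(\delta^{(|n|-k)\bar\nu})$. Hence
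\[
\eps^{(k-|n|)\nu}\,C_n(P)\longrightarrow\frac1{n!}\,\partial^n\langle\Phi+P\rangle(0),\qquad |n|<k,
\]
uniformly on bounded sets of $P$. The limit is an affine map of $P$. Its linear part $P\mapsto\langle P\rangle$ is triangular with unit diagonal, so it has a unique zero. By Brouwer's theorem there are polynomials $P_\eps$, converging to that zero, such that all the $C_n(P_\eps)$ vanish for small $\eps$.

\head{$\bullet$ Conclusion.} With this choice Theorem \ref{main1} applies to \eqref{taylor}, and the last step of its proof gives the convergence of $G^\eps f$. The linear terms converge jointly with the noise, so $u^\eps$ converges.

Consider finally the same system in the continuum. Take $\zeta_n=\partial^n\langle\Phi\rangle(0)/n!$ for $|n|=k$, and $\zeta_n=0$ otherwise. Build $X$, including its piece $j=N$, from mollified Gaussian white noise. This is equation \eqref{macro} with mollified noise. By the arguments above its counterterm is a polynomial of degree less than $k$ in $\nabla^mu$. Its limit noise and limit kernels are those of the lattice model, so by Theorem \ref{main1} the two limits have the same law. This proves Theorem \ref{main3}. \hfill$\rhd$

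\appendix

\section{The lattice Green function}\label{App}

\begin{lem}\label{green}
The function $G(n,\bx)=\mathbf 1_{n\ge1}\pi^{*(n-1)}(\bx)$ is the restriction to $\Z^{1+d}$ of a regular kernel of order $2$, whose rescalings converge to the heat kernel.
\end{lem}

\begin{proof}
Let $\chi$ be an even cutoff equal to $1$ near $0$, on whose support $\frac12\le\hat\pi(q)\le e^{-c|q|^2}$. Let $C$ bound the support of $\pi$. Take $\chi'(t)$ vanishing for $t\le\frac12$ and equal to $1$ for $t\ge1$. Take $\chi''$ even, equal to $1$ on the ball of radius $C$ and supported in the ball of radius $2C$. Set
\[
\tilde G(t,\bx)=\chi'(t)\,\chi''(\bx/t)\int\chi(q)\,\hat\pi(q)^{t-1}e^{iq\cdot\bx}\,\frac{dq}{(2\pi)^d}.
\]
Replace $q$ by $q/\sqrt t$ and integrate by parts. For $t\ge\frac12$, the derivative $\partial^k$ of the integral is $O\big(t^{-(d+|k|)/2}(1+|\bx|/\sqrt t)^{-L}\big)$ for every $L$. So $\tilde G$ satisfies the required bounds. Its rescalings converge to the heat kernel, as $\hat\pi(q)=1-|q|^2+O(|q|^4)$.

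On the lattice, $G-\tilde G$ is supported in $\{n\ge1,\ |\bx|\le2Cn\}$. For $|\bx|\le Cn$ it is exponentially small in $n$, because $|\hat\pi|<1$ away from $2\pi\Z^d$. For $|\bx|>Cn$ one has $G=0$, and $\tilde G$ is smaller than any power of $1/n$. We add to $\tilde G$ a fixed even bump of Euclidean radius less than $\frac12$ at each site, multiplied by the value of $G-\tilde G$ there. This correction is a Schwartz function vanishing for $t\le0$, so it affects neither the bounds nor the limit.
\end{proof}

\end{document}
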